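\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[The sharp bound for eigenvalue ratios]{The sharp upper bound for eigenvalue ratios\\ under nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed weighted Riemannian manifold of nonnegative Bakry-\'Emery Ricci curvature, we prove that $\lambda_k\le k^2\lambda_1$ for every $k$. This lowers the constant in Liu's inequality from $641$ to $1$, and equality is attained in every dimension $n\geq2$. We also prove that $\lambda_k\le C(k/l)^2\lambda_l$ for all $k\ge l$, with a universal constant $C$. Both results hold on compact Alexandrov spaces of nonnegative curvature and for Neumann eigenvalues of bounded convex domains. For convex domains, the first settles a conjecture previously known for $k\le3$. The second confirms Funano's conjecture that ratios of consecutive eigenvalues are universally bounded.
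\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected Riemannian manifold with a probability measure $d\mu=e^{-V}d\mathrm{vol}_M$, where $V\in C^2(M)$. Write
\[
0=\lambda_0<\lambda_1\le\lambda_2\le\cdots
\]
for the eigenvalues of $-\Delta_\mu=-\Delta+\nabla V\cdot\nabla$, repeated according to multiplicity. The Bakry-\'Emery Ricci tensor is $\mathrm{Ric}_\mu=\mathrm{Ric}+\mathrm{Hess}\,V$. Our main result is the following.

\begin{thm}\label{thm:main}
If $\mathrm{Ric}_\mu\ge0$, then for every natural number $k$,
\begin{equation}\label{eq:main}
\lambda_k\le k^2\lambda_1 .
\end{equation}
\end{thm}

Funano and Shioya \cite{FS} discovered that, under this hypothesis, $\lambda_k/\lambda_1$ is bounded in terms of $k$ alone. Funano \cite{F13} obtained a bound exponential in $k$. Liu \cite{Liu} then found the right order of growth by proving
\begin{equation}\label{eq:Liu}
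\lambda_k\le\Big(\frac{16e}{e-1}\Big)^2k^2\lambda_1,
\end{equation}
where the constant is just below $641$. The best constant has been sought mainly for convex domains.

\begin{conj}[{\cite[Conjecture 3.2]{AIM}; see \cite{TZ}}]\label{conj:AIM}
The Neumann eigenvalues of a bounded convex domain in $\R^n$ satisfy $\lambda_k\le k^2\lambda_1$ for all $k$.
\end{conj}

Tang and Zhang \cite{TZ} recently proved the cases $k=2$ and $k=3$, leaving $k\ge4$ open. On an interval with a convex weight $V$, inequality \eqref{eq:main} follows from the theorem of Ashbaugh and Benguria \cite{AB} on Dirichlet eigenvalues for nonnegative potentials. Indeed, if $f$ is a nonconstant Neumann eigenfunction, then $e^{-V/2}f'$ is a Dirichlet eigenfunction for the potential $V'^2/4+V''/2$.

Closed manifolds can give equality in \eqref{eq:main}.

\begin{example}\label{ex:Klein}
Divide the flat torus $(\R/2\pi\mathbb Z)\times(\R/2\epsilon\mathbb Z)$ by the free involution $(x,y)\mapsto(-x,y+\epsilon)$. On the resulting Klein bottle, the eigenfunctions independent of $y$ are the multiples of $\cos jx$. The rest of the spectrum lies in $[\pi^2/\epsilon^2,\infty)$. If $\epsilon<\pi/k$, then $\lambda_j=j^2$ for all $j\le k$. Products with small tori have the same property in every dimension $n\ge3$, and thin boxes have it among convex domains.
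\end{example}

Our second result compares any two positive eigenvalues.

\begin{thm}\label{thm:kl}
If $\mathrm{Ric}_\mu\ge0$, then for all natural numbers $k\ge l$,
\begin{equation}\label{eq:kl}
\lambda_k\le C\Big(\frac kl\Big)^2\lambda_l,\qquad C=10^{10}.
\end{equation}
In particular, $\lambda_{k+1}\le\lambda_{2k}\le4C\lambda_k$ for every $k\geq1$.
\end{thm}

Funano conjectured that $\lambda_{k+1}/\lambda_k$ is bounded by a universal constant; see \cite{F13,F17} and the discussion in \cite{F23}. For convex domains in $\R^n$, he proved $\lambda_{k+1}\le cn^4\lambda_k$ in \cite{F23}, and \eqref{eq:kl} with $C=cn^{10}$ in \cite{F26}. Theorem \ref{thm:kl} removes the dependence on the dimension. By Example \ref{ex:Klein}, the factor $(k/l)^2$ has the right order throughout the range $k\geq l$. The value of $C$, unlike the constant in \eqref{eq:main}, is certainly not the best possible. We do not know whether $\sqrt{\lambda_{k+l}}\le\sqrt{\lambda_k}+\sqrt{\lambda_l}$ always holds; this would contain both theorems.

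The proofs do not need smoothness (see Section \ref{sec:ext}).

\begin{thm}\label{thm:RCD}
Inequalities \eqref{eq:main} and \eqref{eq:kl} hold on every compact $\mathrm{RCD}(0,n)$ space, $n<\infty$, other than a point. In particular, they hold on compact finite-dimensional Alexandrov spaces of nonnegative curvature, and for the Neumann eigenvalues of bounded convex domains in $\R^n$.
\end{thm}

Thus Conjecture \ref{conj:AIM} is true.

\subsection{An approach via the ratio $u/|\nabla u|$}
Liu obtains \eqref{eq:Liu} by combining the improved Cheeger inequality of Kwok et al.\ \cite{KLLOT} with the Buser--Ledoux inequality \cite{Led}, and each step costs a constant. Tang and Zhang use polynomials in a first eigenfunction $u$, together with weighted Bochner inequalities. We also start from $u$, but our test functions have the form
\[
|\nabla u|^{k^2/2}\,\varphi\big(u/|\nabla u|\big).
\]
Because they are homogeneous in $(u,|\nabla u|)$, their Rayleigh quotients are determined by three measures on the line. The eigenvalue equation and Bochner's inequality give a closed system for these measures. It differs from the system of a weighted interval by a single nonnegative measure. We count the zeros of the resulting Sturm--Liouville problem by comparing its Pr\"ufer angle with a barrier. For the exponent $k^2/2$, the contribution of the extra measure to this comparison is a sum of squares.

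Pr\"ufer angles are also the tool of \cite{AB}, although the barrier here is different. Comparing $(u,|\nabla u|)$ with one-dimensional models is familiar from lower bounds for $\lambda_1$ \cite{Kr,BQ}.

For Theorem \ref{thm:kl} we use the map $M\to\R^l$ given by the first $l$ eigenfunctions, and its isotropy, as do Lee, Oveis Gharan and Trevisan \cite{LOT}. We do not partition its image. Instead, we compose it with a map into Hilbert space and estimate traces.

\subsection{Applications}
Theorem \ref{thm:main} improves the constants in Liu's higher-order Buser--Ledoux and Gromov--Milman inequalities. Theorem \ref{thm:kl} removes the shift of index from the logarithmic higher-order Cheeger inequality when $\mathrm{Ric}_\mu\ge0$. These consequences are given in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}
Integrals over subsets of $M$ are taken with respect to $\mu$. We use the product and chain rules in $W^{1,2}(\mu)$. We also use locality: $\nabla f=0$ almost everywhere on $f^{-1}(E)$ whenever $E\subset\R$ is Lebesgue null. Eigenfunctions and their gradients are bounded. By \emph{testing} the equation $-\Delta_\mu u=\lambda u$ with $\phi\in W^{1,2}(\mu)$, we mean using the identity
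\[
\int\langle\nabla\phi,\nabla u\rangle=\lambda\int\phi u.
\]

The hypothesis $\mathrm{Ric}_\mu\ge0$ implies that the heat semigroup $P_t$ satisfies
\begin{equation}\label{eq:BE}
|\nabla P_tf|\le P_t|\nabla f|,\qquad f\in W^{1,2}(\mu);
\end{equation}
see \cite{BGL,Sav}. Curvature enters our proofs only through the following standard consequence.

\begin{lemma}\label{lem:Kato}
Let $-\Delta_\mu u=\lambda u$ and $g=|\nabla u|$. Then $g\in W^{1,2}(\mu)$ and
\[
\int\langle\nabla\phi,\nabla g\rangle\le\lambda\int\phi g\qquad\text{for all }0\le\phi\in W^{1,2}(\mu).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:BE}, $e^{-\lambda t}g\le P_tg$. Hence $t^{-1}\int\phi\,(g-P_tg)\le\lambda\int\phi g$ for nonnegative $\phi\in L^2(\mu)$. Taking $\phi=g$ and using the spectral theorem gives $g\in W^{1,2}(\mu)$. Now let $t\to0$.
\end{proof}

Let $a\ge1$, and let $\varphi$ be a compactly supported Lipschitz function on $\R$. Then $g^a\varphi(u/g)$, extended by zero to $\{g=0\}$, belongs to $W^{1,2}(\mu)$, and the chain rule computes its gradient on $\{g>0\}$. Indeed, it is the limit of the functions $(g-\epsilon)_+^a\varphi(u/\max\{g,\epsilon\})$, whose gradients are dominated by a constant multiple of $|\nabla u|+|\nabla g|$.

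\begin{lemma}\label{lem:minmax}
Suppose that $F_0,\dots,F_k\in W^{1,2}(\mu)$ are nonzero, that $F_iF_j=0$ for $i\ne j$, and that $\int|\nabla F_j|^2\le\Lambda\int F_j^2$ for each $j$. Then $\lambda_k\le\Lambda$.
\end{lemma}
\begin{proof}
By locality, the functions are orthogonal for the energy as well as in $L^2(\mu)$. Apply the min-max principle to their span.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Rescale so that $\lambda_1=1$. Let $u$ be a corresponding eigenfunction and let $g=|\nabla u|$. Fix $k\ge2$ and put
\[
p=k^2,\qquad q=p/2,\qquad b=b(s)=p-1-s^2 .
\]
On $\{g>0\}$ define
\[
s=\frac ug,\qquad \nu=\frac{\nabla u}g,\qquad X=\frac{\nabla g}g+s\nu .
\]
Then $|\nu|=1$ and
\begin{equation}\label{eq:grads}
\nabla g=g(X-s\nu),\qquad\nabla s=(1+s^2)\nu-sX .
\end{equation}
We also write $s$ for the coordinate on $\R$. Let $m_0,m_1,m_2$ be the images under $s:\{g>0\}\to\R$ of the measures
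\[
g^p\mu,\qquad g^p\langle X,\nu\rangle\mu,\qquad g^p|X|^2\mu .
\]
They are finite, and the matrix of measures
$\mathsf m=\left(\begin{smallmatrix}m_0&m_1\\m_1&m_2\end{smallmatrix}\right)$ is positive semidefinite.

The first three lemmas describe the structure of $\mathsf m$.

\begin{lemma}\label{lem:system}
There are functions $J,N$ of locally bounded variation on $\R$, and a Radon measure $\gamma\ge0$, such that
\begin{align}
J\,ds&=(1+s^2)m_0-sm_1,& N\,ds&=(1+s^2)m_1-sm_2,\label{eq:JN}\\
dJ&=(p-1)m_1-psm_0,& dN&=(p-1)m_2-psm_1+\gamma.\label{eq:dJN}
\end{align}
Moreover, for $t>0$,
\begin{equation}\label{eq:tail}
t^{p-1}J(t+)=\int_{\{u>tg\}}u^{p-2}\big(u^2-(p-1)g^2\big).
\end{equation}
\end{lemma}
\begin{proof}
At first, let $J,N$ denote the distributions given by the right-hand sides in \eqref{eq:JN}. By \eqref{eq:grads}, they are the images of $g^p\langle\nu,\nabla s\rangle\mu$ and $g^p\langle X,\nabla s\rangle\mu$. For $\varphi\in C_c^\infty(\R)$, the function $\phi=g^{p-1}\varphi(s)$ satisfies
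\[
\nabla\phi=g^{p-1}\big[\varphi'\nabla s+(p-1)\varphi\,(X-s\nu)\big].
\]
Testing the equation for $u$ with $\phi$ gives $J'=(p-1)(m_1-sm_0)-sm_0$. Lemma \ref{lem:Kato}, applied with $\varphi\ge0$, gives
\[
(N-sJ)'\ge(p-1)(m_2-2sm_1+s^2m_0)-m_0 .
\]
Adding $(sJ)'=J+sJ'$, we get $N'\ge(p-1)m_2-psm_1$. A nonnegative distribution is a Radon measure. So $J'$ and $N'$ are Radon measures, and \eqref{eq:JN} and \eqref{eq:dJN} follow.

On $(0,\infty)$ these equations imply
\begin{equation}\label{eq:unimodal}
d(s^{p-1}J)=s^{p-2}b\,m_0 .
\end{equation}
Thus $t^{p-1}J(t+)$ is the integral of $u^{p-2}((p-1)g^2-u^2)$ over $\{0<u\le tg\}$. Its integral over all of $\{u>0\}$ vanishes, as we see by testing with $u_+^{p-1}$. This proves \eqref{eq:tail}.
\end{proof}

Replacing $u$ by $-u$ replaces $J(s)$ by $J(-s)$ and $N(s)$ by $-N(-s)$. In particular, \eqref{eq:tail} has a counterpart on the negative axis. Set
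\[
A=(1+s^2)J-sN .
\]
Then $A\,ds$ is the image of $g^p|\nabla s|^2\mu$.

\begin{lemma}\label{lem:pos}
Both one-sided limits of $J$ and of $A$ are positive at every point of $\R$.
\end{lemma}
\begin{proof}
By symmetry it suffices to consider $s\ge0$. By \eqref{eq:JN}, $m_0$ has no atom at $0$, so neither does $m_1$. Hence $J$ is continuous at $0$.

We first show that $J(0)>0$. For bounded $h\in W^{1,2}(\mu)$, testing with $h\min\{u_+/\epsilon,1\}$ gives
\[
\mathcal F(h):=\int_{\{u>0\}}\big(uh-\langle\nabla h,\nabla u\rangle\big)
=\lim_{\epsilon\to0}\frac1\epsilon\int_{\{0<u<\epsilon\}}hg^2 .
\]
So $\mathcal F$ is a positive functional. By \eqref{eq:tail}, $J$ tends to $0$ at infinity. Integrating \eqref{eq:dJN} over $(0,\infty)$ therefore gives $J(0)=\mathcal F(g^{p-1})$. For $h_\delta=\min\{g/\delta,1\}^{p-1}$ we have
\[
\mathcal F(h_\delta)\le\delta^{1-p}J(0),\qquad
|\langle\nabla h_\delta,\nabla u\rangle|\le(p-1)|\nabla g|\mathbf 1_{\{0<g<\delta\}} .
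\]
As $\delta\to0$, the second bound shows that $\mathcal F(h_\delta)\to\int_{\{u>0,\,g>0\}}u$. This limit is positive, because $\int_{\{u>0\}}g^2=\int u_+^2>0$. Hence $J(0)>0$.

Next let $a=\operatorname{ess\,sup}u$ and $0<a'<a$. Testing with $(u-a')_+$ gives
\[
\int_{\{u>a'\}}g^2\le\frac{a-a'}{a'}\int_{\{u>a'\}}u^2 .
\]
Letting $a'\to a$, we find that $\mu\{u>tg\}>0$ for every $t>0$. By \eqref{eq:tail}, $J(t+)>0$ for all large $t$. By \eqref{eq:unimodal}, $s^{p-1}J$ is nondecreasing up to $\sqrt{p-1}$ and nonincreasing afterwards. This proves the assertion about $J$.

The Cauchy--Schwarz inequality for $\nu$ and $\nabla s$ gives $J^2\le A\,dm_0/ds$ almost everywhere, where $dm_0/ds$ is the density of the absolutely continuous part. Consequently $A>0$ almost everywhere and $1/A$ is locally integrable. We have $A(0\pm)=J(0)>0$. From \eqref{eq:JN} and \eqref{eq:dJN},
\[
dA=(p-2)(N-sJ)\,ds-s\gamma .
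\]
Near any $t>0$ we therefore have $dA\le C_t\,ds$ for some constant $C_t$. Thus $A(t-)\ge A(t+)$. If $A(t+)=0$, then $A(s)\le C_t(s-t)$ just to the right of $t$, which contradicts the integrability of $1/A$.
\end{proof}

We may now define
\[
\kappa=\frac NJ,\qquad D=\frac AJ=1+s^2-s\kappa>0 .
\]
On a weighted interval on which $u$ increases, $\kappa$ is $V'$, the function $D$ is the derivative of $s$ in arclength, and the measure $\beta$ below is zero.

\begin{lemma}\label{lem:decomp}
There is a Radon measure $\beta\ge0$ such that
\begin{equation}\label{eq:dJN2}
\begin{aligned}
dJ&=\frac JD\big((p-1)\kappa-ps\big)ds+sb\,\beta,\\
dN&=\frac ND\big((p-1)\kappa-ps\big)ds+(1+s^2)b\,\beta+\gamma .
\end{aligned}
\end{equation}
Furthermore, $m_0\ge(J/D)\,ds$. If $F=g^q\varphi(s)$ with $\varphi$ Lipschitz, then for every bounded interval $I$,
\begin{equation}\label{eq:energy}
\begin{aligned}
\int_{\{g>0,\,s\in I\}}\big(|\nabla F|^2-pF^2\big)
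={}&\int_I\frac JD\Big[\big(D\varphi'+q(\kappa-s)\varphi\big)^2-p\varphi^2\Big]ds\\
&+\int_I(q^2-ps^2)\varphi^2\,d\beta .
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Let $v=(1+s^2,-s)^T$. Then $\mathsf mv=(J,N)^Tds$ and $v^T\mathsf mv=A\,ds$. By the Cauchy--Schwarz inequality, $\mathsf m-A^{-1}(J,N)^T(J,N)\,ds$ is positive semidefinite. It also annihilates $v$. Hence, for some $\beta\ge0$,
\[
\mathsf m=\frac JD\begin{pmatrix}1&\kappa\\\kappa&\kappa^2\end{pmatrix}ds
+\begin{pmatrix}s^2&s(1+s^2)\\s(1+s^2)&(1+s^2)^2\end{pmatrix}\beta .
\]
This gives the bound on $m_0$, and substitution in \eqref{eq:dJN} gives \eqref{eq:dJN2}.

By \eqref{eq:grads}, $\nabla F=g^q(c_0\nu+c_1X)$, where $c_0=(1+s^2)\varphi'-qs\varphi$ and $c_1=q\varphi-s\varphi'$. Any bounded Borel version of $\varphi'$ may be used here. Since
\[
c_0+\kappa c_1=D\varphi'+q(\kappa-s)\varphi,\qquad sc_0+(1+s^2)c_1=q\varphi,
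\]
formula \eqref{eq:energy} follows.
\end{proof}

We next construct the barrier. In the following lemma $s$ and $\kappa$ are independent variables, and $D=1+s^2-s\kappa$.

\begin{lemma}\label{lem:barrier}
There is a smooth real function $\zeta$ on $\{(s,\kappa):D>0\}$ with the following properties.
\begin{enumerate}
\item[(i)] $D\,\partial_\kappa\zeta=-\frac12(\sin^2\zeta+b\cos^2\zeta)\le0$.
\item[(ii)] $D\,\partial_s\zeta\le\sin^2\zeta-\kappa\sin\zeta\cos\zeta+p\cos^2\zeta$.
\item[(iii)] If $R>\sqrt{p-1}$ and $c=\sqrt{R^2-p+1}$, then, wherever defined,
\[
\zeta(-R,\kappa)<-\arctan c,\qquad\zeta(R,\kappa)>(k-1)\pi+\arctan c .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $s=-\cot\alpha$ with $0<\alpha<\pi$. Let $\zeta(s,0)$ be the continuous polar angle of the vector $(\sin k\alpha,-k\cos k\alpha)$, increasing from $-\pi/2$ to $k\pi-\pi/2$. For fixed $s$, the set $\{\kappa:D>0\}$ is an interval containing $0$. Extend $\zeta$ to that interval by the differential equation in (i). The extension is smooth in both variables.

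Put $Z=\tan\zeta$. The set where $Z$ is finite is dense, since $\partial_\kappa\zeta\ne0$ when $\cos\zeta=0$. On that set,
\[
DZ_\kappa=-\tfrac12(Z^2+b),\qquad Z(s,0)=-k\cot k\alpha .
\]
At $\kappa=0$ we have
\[
Z^2+b=\frac{k^2}{\sin^2k\alpha}-\frac1{\sin^2\alpha}>0,
\]
because $|\sin k\alpha|<k\sin\alpha$. Thus $\sin^2\zeta+b\cos^2\zeta>0$ at $\kappa=0$. The zeros of this expression are stationary solutions of the equation in $\kappa$, so it stays positive. This proves (i).

For (ii), set $E=Z^2-\kappa Z+p-DZ_s$. Since $ds/d\alpha=1+s^2$, we have $E(s,0)=0$. Differentiating the equation for $Z_\kappa$ in $s$ gives $DZ_{s\kappa}=s-ZZ_s-(2s-\kappa)Z_\kappa$. Hence
\[
E_\kappa=2(Z+s-\kappa)Z_\kappa+(Z+s)(Z_s-1).
\]
Multiply by $D$ and use $D(Z_s-1)=Z^2+b-\kappa(Z-s)-E$. The result is
\[
DE_\kappa=(p-1)\kappa-(Z+s)E .
\]
The function $\widetilde E=E\cos^2\zeta$ extends smoothly, as the right-hand side of (ii) minus the left-hand side. It satisfies
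\[
D\widetilde E_\kappa=(p-1)\kappa\cos^2\zeta+\big((b-1)\sin\zeta\cos\zeta-s\big)\widetilde E
\]
on a dense set, and hence everywhere. The source term has the sign of $\kappa$, and $\widetilde E(s,0)=0$. So $\widetilde E\ge0$ on both sides of $\kappa=0$.

For (iii), at $s=-R$ we have $\sin\alpha<1/k$ and $\alpha<\pi/2$, so $k\alpha<\pi/2$. Therefore $Z(-R,0)<0$, and $Z(-R,0)^2>-b=c^2$. This gives $\zeta(-R,0)<-\arctan c$. The constant $-\arctan c$ is a stationary solution of the equation in $\kappa$, so the inequality persists for all $\kappa$. The argument at $s=R$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $R>\sqrt{p-1}$ so that $\pm R$ are not atoms of $\beta+\gamma$, and put
\[
c=\sqrt{R^2-p+1},\qquad\Lambda=pR/c>p.
\]
We shall prove that $\lambda_k\le\Lambda$. Letting $R\to\infty$ then gives \eqref{eq:main}.

\emph{Step 1: a change of parameter.}
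The purpose of this step is to spread out the singular parts of $\beta$ and $\gamma$. Let $\omega=ds+\beta+\gamma$ on $[-R,R]$, with total mass $T$. Let $s:[0,T]\to[-R,R]$ be the generalized inverse of its distribution function. This map is nondecreasing and $1$-Lipschitz, and it sends Lebesgue measure to $\omega$. Its intervals of constancy correspond to the atoms of $\omega$.

Write $\dot s,\dot\beta,\dot\gamma\in[0,1]$ for the densities of $ds,\beta,\gamma$ with respect to $\omega$, evaluated at $s(\tau)$. The first of these is the derivative of $s(\tau)$ almost everywhere. Regard $J$ and $N$ as functions of $\tau$, interpolating affinely between their one-sided limits on each interval of constancy. They are then Lipschitz. By Lemma \ref{lem:pos}, $J$ and $A=(1+s^2)J-sN$ are positive on $[0,T]$. Define $\kappa$ and $D$ as before, and set $\dot x=\dot s/D\ge0$. Then \eqref{eq:dJN2} becomes
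\begin{equation}\label{eq:tau}
\dot J=J\big((p-1)\kappa-ps\big)\dot x+sb\dot\beta,\qquad J\dot\kappa=bD\dot\beta+\dot\gamma .
\end{equation}

\emph{Step 2: the angle comparison.}
Solve the linear system
\begin{equation}\label{eq:SL}
\begin{aligned}
\dot\varphi&=\big(\psi-q(\kappa-s)\varphi\big)\dot x,\\
\frac d{d\tau}(J\psi)&=J\big(q(\kappa-s)\psi-p\varphi\big)\dot x+(q^2-ps^2)\varphi\dot\beta,
\end{aligned}
\end{equation}
with $\varphi(0)=-1$ and $\psi(0)=p/c$. Let $\vartheta$ be the continuous polar angle of $(\psi,p\varphi)$ with $\vartheta(0)=-\arctan c$. Using \eqref{eq:tau} and $p=2q$, we find $\dot\vartheta=H(\tau,\vartheta)$, where
\begin{align*}
H(\tau,\theta)={}&\big(\sin^2\theta-\kappa\sin\theta\cos\theta+p\cos^2\theta\big)\dot x\\
&+\Big[\big(s^2-\tfrac p4\big)\sin^2\theta+sb\sin\theta\cos\theta\Big]\frac{\dot\beta}J .
\end{align*}

Now evaluate the barrier along the path, writing $\zeta=\zeta(s(\tau),\kappa(\tau))$. Lemma \ref{lem:barrier} and \eqref{eq:tau} give
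\[
H(\tau,\zeta)-\dot\zeta=\widetilde E\,\dot x+\frac{\sin^2\zeta+b\cos^2\zeta}{2DJ}\,\dot\gamma+\frac BJ\,\dot\beta,
\]
where $\widetilde E\ge0$ is the defect in part (ii) of that lemma, and
\begin{align*}
B&=\big(s^2-\tfrac p4\big)\sin^2\zeta+sb\sin\zeta\cos\zeta+\tfrac b2(\sin^2\zeta+b\cos^2\zeta)\\
&=\tfrac12\big(s\sin\zeta+b\cos\zeta\big)^2+\tfrac{p-2}4\sin^2\zeta\ \ge0 .
\end{align*}
Thus $\dot\zeta\le H(\tau,\zeta)$ almost everywhere. The function $H$ is uniformly Lipschitz in $\theta$, and $\zeta<\vartheta$ at $\tau=0$ by Lemma \ref{lem:barrier}(iii). Gronwall's inequality gives $\zeta\le\vartheta$ on $[0,T]$. By (iii) again,
\begin{equation}\label{eq:winding}
\vartheta(T)>(k-1)\pi+\arctan c .
\end{equation}

\emph{Step 3: the test functions.}
By the first equation in \eqref{eq:SL}, $\varphi$ is a Lipschitz function of $s\in[-R,R]$, and $D\varphi'+q(\kappa-s)\varphi=\psi$ for almost every $s$. Also,
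\[
\frac d{d\tau}(J\psi\varphi)=J(\psi^2-p\varphi^2)\dot x+(q^2-ps^2)\varphi^2\dot\beta .
\]
Consequently, if each endpoint of $I$ is either a zero of $\varphi$ or one of $\pm R$, then the quantity \eqref{eq:energy} equals the increment of $J\psi\varphi$ across $I$.

For $1\le j\le k$, let $\tau_j$ be the first time at which $\vartheta=(j-1)\pi$. These times exist by \eqref{eq:winding}. Put $s_j=s(\tau_j)$. Then $\varphi$ vanishes at each $s_j$, but not identically between consecutive ones, so $-R<s_1<\dots<s_k$. For $1\le j\le k-1$, define
\[
F_j=g^q\varphi(s)\mathbf 1_{\{s_j<s<s_{j+1}\}} .
\]
These functions are nonzero, since $m_0\ge(J/D)\,ds$, and they satisfy $\int|\nabla F_j|^2=p\int F_j^2$.

If $\vartheta(T)\ge k\pi$, there is a further zero $s_{k+1}$, and we define $F_k$ in the same way. Otherwise \eqref{eq:winding} shows that $\varphi\neq0$ and $\psi/\varphi=p\cot\vartheta<p/c$ at $\tau=T$. In this case set
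\[
F_k=\begin{cases}
g^q\varphi(s)&\text{on }\{s_k<s\le R\},\\
\varphi(R)(u/R)^q&\text{on }\{u>Rg\},\\
0&\text{elsewhere},
\end{cases}
\]
where $\varphi(R)$ is the value at $s=R$. This function belongs to $W^{1,2}(\mu)$, because it is a multiple of $u_+^q$ plus a function of the type discussed in Section \ref{sec:prelim}. The first region contributes at most $(p/c)J(R)\varphi(R)^2$ to $\int(|\nabla F_k|^2-\Lambda F_k^2)$. Since $q^2\le\Lambda(p-1)$, formula \eqref{eq:tail} bounds the contribution of the second region:
\begin{align*}
\frac{\varphi(R)^2}{R^p}\int_{\{u>Rg\}}u^{p-2}\big(q^2g^2-\Lambda u^2\big)
&\le-\frac{\Lambda\varphi(R)^2}{R^p}\int_{\{u>Rg\}}u^{p-2}\big(u^2-(p-1)g^2\big)\\
&=-\frac pcJ(R)\varphi(R)^2 .
\end{align*}
Hence $\int|\nabla F_k|^2\le\Lambda\int F_k^2$.

Finally, define $F_0$ to be $g^q\varphi(s)$ on $\{-R\le s<s_1\}$, to be $-(|u|/R)^q$ on $\{u<-Rg\}$, and to be zero elsewhere. By the initial conditions, the first region contributes at most $(p/c)J(-R)$ to $\int(|\nabla F_0|^2-\Lambda F_0^2)$. The preceding estimate, applied to $-u$, shows that the second contributes at most $-(p/c)J(-R)$.

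Lemma \ref{lem:minmax} applies to $F_0,\dots,F_k$ and gives $\lambda_k\le\Lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:kl}}\label{sec:kl}
Replacing $l$ by an index that minimizes $\lambda_j/j^2$ over $1\le j\le l$ only strengthens \eqref{eq:kl}. After rescaling, we may therefore assume that $\lambda_l=1$ and $\lambda_j\ge j^2/l^2$ for $j\le l$. Then
\[
S:=\lambda_1+\dots+\lambda_l\ge l/3 .
\]
Let $f_0,f_1,\dots$ be an orthonormal basis of eigenfunctions, and put
\[
\Phi=(f_1,\dots,f_l),\quad\Psi=-\Delta_\mu\Phi,\quad\sigma=|\Phi|,\quad G=\Big(\sum_{j=1}^l|\nabla f_j|^2\Big)^{1/2}.
\]
We have $|\nabla\sigma|\le G$ and
\begin{equation}\label{eq:norms}
\int\sigma^2\le3S,\qquad\int G^2=S,\qquad\int|\Psi|^2\le S,\qquad\int|\nabla G|^2\le S .
\end{equation}
The last bound follows from $|\nabla G|^2\le\sum_j|\nabla|\nabla f_j||^2$ and Lemma \ref{lem:Kato} with $\phi=g=|\nabla f_j|$. Orthonormality also gives
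\begin{equation}\label{eq:iso}
\int\langle\Phi,e\rangle^2=1\qquad\text{for every unit vector }e\in\R^l .
\end{equation}

Curvature ensures that $\sigma$ and $G$ cannot be concentrated on different parts of $M$.

\begin{lemma}\label{lem:overlap}
The function $w=\min\{4\sigma,G\}$ satisfies $\int w^2\ge S/2$.
\end{lemma}
\begin{proof}
Test $-\Delta_\mu\Phi=\Psi$ componentwise with $w\Phi/\sigma$, taken to be zero where $\sigma=0$. This is a Sobolev map, as one sees by first replacing $w$ with $(w-\epsilon)_+$. On $\{4\sigma\le G\}$, the pairing of its gradient with $\nabla\Phi$ is $4G^2$. On the complement the pairing is
\[
\langle\nabla G,\nabla\sigma\rangle+\frac G\sigma\big(G^2-|\nabla\sigma|^2\big)\ge-G|\nabla G| .
\]
Thus \eqref{eq:norms} gives
\[
4\int_{\{4\sigma\le G\}}G^2\le\int G|\nabla G|+\int G|\Psi|\le2S .
\]
At least half of $\int G^2$ therefore comes from the set where $w=G$.
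\end{proof}

For $x,y\in\{\sigma>0\}$, define
\[
\rho(x,y)=\frac{\min_\pm|\Phi(y)\pm\Phi(x)|}{\sigma(x)} .
\]
Let $\Pi$ be the measure $\sigma(x)^2G(y)^2\,d\mu(x)\,d\mu(y)$ on $\{\sigma>0\}^2$. The next estimate is proved in the manner of the monotonicity formula for minimal submanifolds.

\begin{lemma}\label{lem:smallball}
For $0<r\le1/2$ we have $\Pi\{\rho<r\}\le\frac{15}2rS$.
\end{lemma}
\begin{proof}
Fix $z\in\R^l\setminus\{0\}$. Put $h=|\Phi-z|/|z|$ and $\eta(t)=(1/\max\{t,r\}-2)_+$. Testing with $\eta(h)(\Phi-z)$ gives
\[
\int\big(\eta(h)G^2+h\eta'(h)|z|^2|\nabla h|^2\big)=\int\eta(h)\langle\Phi-z,\Psi\rangle .
\]
Since $\eta'\le0$ and $|z||\nabla h|\le G$, the left-hand side is at least
\[
\frac1r\int_{\{h<r\}}G^2-2\int_{\{h<1/2\}}G^2 .
\]
On $\{h<1/2\}$ we have $h\eta(h)\le1$ and $|z|\le2\sigma$. It follows that
\[
\int_{\{h<r\}}G^2\le2r\int_{\{h<1/2\}}\big(G^2+\sigma|\Psi|\big).
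\]
Apply this with $z=\Phi(x)$ and with $z=-\Phi(x)$; the two sets $\{h<1/2\}$ are disjoint. Add the inequalities and integrate against $\sigma(x)^2d\mu(x)$.

If $\rho(x,y)<1/2$, then $\Phi(x)$ lies within $\sigma(x)/2$ of the line $\R\Phi(y)$. Hence $\sigma(x)^2\le\frac43\langle\Phi(x),\Phi(y)/\sigma(y)\rangle^2$. By \eqref{eq:iso}, the integral of $\sigma(x)^2$ over such $x$ is at most $4/3$ for each $y$. Fubini's theorem and \eqref{eq:norms} now give
\[
\Pi\{\rho<r\}\le\frac83r\int\big(G^2+\sigma|\Psi|\big)\le\frac83(1+\sqrt3)rS\le\frac{15}2rS .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kl}]
For $z\in\R^l\setminus\{0\}$, let $\Xi(z)\in L^2((0,\infty);\R^l)$ be the function $t\mapsto\sqrt2\,e^{-t|z|^2}z$. Then
\[
\langle\Xi(z),\Xi(z')\rangle=\frac{2\langle z,z'\rangle}{|z|^2+|z'|^2}=1-\frac{|z-z'|^2}{|z|^2+|z'|^2}.
\]
In particular, $|\Xi|=1$ and $|d\Xi|=|dz|/|z|$. For a natural number $m$, to be chosen below, define the Hilbert space valued map
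\[
\Theta=w\,\Xi(\Phi)^{\otimes m},
\]
with $\Theta=0$ where $\sigma=0$. Its coordinates are Sobolev functions, by the truncation used in Lemma \ref{lem:overlap}. On $\{\sigma>0\}$,
\[
|\nabla\Theta|^2=|\nabla w|^2+m\frac{w^2G^2}{\sigma^2}\le|\nabla G|^2+16(1+m)G^2 .
\]
Put $t_j=|\int\Theta f_j|^2$ for $j\ge0$. Parseval's identity, Lemma \ref{lem:overlap} and \eqref{eq:norms} give
\begin{equation}\label{eq:traces}
\sum_jt_j=\int w^2\ge\frac S2,\qquad\sum_j\lambda_jt_j=\int|\nabla\Theta|^2\le33mS .
\end{equation}

Let $\chi(x,y)=\langle\Xi(\Phi(x)),\Xi(\Phi(y))\rangle$. Then $t_j$ is the coefficient of $f_j(x)f_j(y)$ in the kernel $w(x)w(y)\chi(x,y)^m$. By Bessel's inequality in $L^2(\mu\otimes\mu)$,
\[
\sum_jt_j^2\le\iint w(x)^2w(y)^2\chi^{2m}\le16\int\chi^{2m}\,d\Pi .
\]
Since $\sigma(y)\le(1+\rho)\sigma(x)$, we have
\[
1-|\chi|\ge\frac{\rho^2}{1+(1+\rho)^2}.
\]
On $\{\rho<1/2\}$ this gives $\chi^{2m}\le e^{-m\rho^2/2}$. Lemma \ref{lem:smallball} then yields
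\[
\int_{\{\rho<1/2\}}\chi^{2m}\,d\Pi\le\frac{15}2S\int_0^\infty mr^2e^{-mr^2/2}\,dr=\frac{15}2\sqrt{\frac\pi{2m}}\;S .
\]
On $\{\rho\ge1/2\}$ we have $|\chi|\le12/13$. Moreover, $|\chi|\le|\langle\Phi(x),\Phi(y)\rangle|/(\sigma(x)\sigma(y))$, so \eqref{eq:iso} gives $\int\chi^2d\Pi\le S$. Therefore
\[
\int_{\{\rho\ge1/2\}}\chi^{2m}\,d\Pi\le e^{-2(m-1)/13}S\le\frac{3S}{2\sqrt m}.
\]
The two contributions add up to at most $11S/\sqrt m$. Hence $\sum_jt_j^2\le176S/\sqrt m$.

Choose $m=\lceil(8448k/l)^2\rceil$. Since $l\le3S$, the Cauchy--Schwarz inequality gives
\[
\sum_{j=0}^{k-1}t_j\le\Big(\frac{176kS}{\sqrt m}\Big)^{1/2}\le\frac S4 .
\]
By \eqref{eq:traces}, $\sum_{j\ge k}t_j\ge S/4$, and thus $\lambda_kS/4\le33mS$. We conclude that $\lambda_k\le132m\le10^{10}(k/l)^2$.
\end{proof}

\section{Applications and extensions}\label{sec:app}

\subsection{Multi-way isoperimetric constants}
For a Borel set $U\subset M$, let $\mu^+(U)$ be its lower outer Minkowski content. Put
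\[
h_k=\inf\max_{0\le i\le k}\frac{\mu^+(U_i)}{\mu(U_i)},
\]
where the infimum is over disjoint Borel sets $U_0,\dots,U_k$ of positive measure.

\begin{thm}\label{thm:iso}
There is a universal constant $C'$ such that, if $\mathrm{Ric}_\mu\ge0$, then for every $k\ge1$,
\[
\frac{\sqrt{\lambda_k}}{\sqrt\pi\,k}\le h_1\le h_k\le C'\sqrt{\lambda_k\log(1+k)} .
\]
\end{thm}
\begin{proof}
De Ponti and Mondino \cite{DPM} proved $\lambda_1\le\pi h_1^2$ under this curvature condition. Together with Theorem \ref{thm:main}, this gives the first inequality. The second is immediate from the definition. The inequality $h_k\le C_1\sqrt{\lambda_{2k}\log(1+k)}$, with $C_1$ universal, is due to Lee, Oveis Gharan and Trevisan \cite{LOT} for graphs and to Miclo \cite{Mic} for manifolds; see also \cite[Section 4.1]{Liu}. Now use $\lambda_{2k}\le4C\lambda_k$ from Theorem \ref{thm:kl}.
\end{proof}

The corresponding lower bound in \cite{Liu} has approximately $57$ in place of $\sqrt\pi$.

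\subsection{Observable diameter}
For $0<\epsilon<1$, let $\mathrm{ObsDiam}((M,\mu);-\epsilon)$ be the supremum, over $1$-Lipschitz functions $f$, of the least length of an interval carrying $f_*\mu$-measure at least $1-\epsilon$. The Gromov--Milman inequality, in the form given in \cite{F13}, bounds this quantity by $6\lambda_1^{-1/2}\log(2/\epsilon)$. Theorem \ref{thm:main} therefore implies the following estimate, which appears in \cite{Liu} with $152$ in place of $6$.

\begin{thm}
If $\mathrm{Ric}_\mu\ge0$, then for every $k\ge1$,
\[
\mathrm{ObsDiam}((M,\mu);-\epsilon)\le\frac{6k}{\sqrt{\lambda_k}}\log\frac2\epsilon .
\]
\end{thm}

\subsection{Extensions to Alexandrov spaces and convex domains}\label{sec:ext}
\begin{proof}[Proof of Theorem \ref{thm:RCD}]
Sections \ref{sec:main} and \ref{sec:kl} used only the calculus rules of Section \ref{sec:prelim}, a discrete spectrum with $\lambda_1>0$, estimate \eqref{eq:BE}, and the boundedness of eigenfunctions and their gradients. Neither continuity of $|\nabla u|$ nor regularity of level sets was needed.

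On a compact $\mathrm{RCD}(0,n)$ space, the Cheeger energy is a strongly local Dirichlet form with a carr\'e du champ obeying these calculus rules \cite{AGS}. Estimate \eqref{eq:BE} is a theorem of Savar\'e \cite{Sav}. For each $t>0$ the heat kernel is bounded above and below by positive constants \cite{JLZ}. Hence the spectrum is discrete and $\lambda_1>0$. An eigenfunction satisfies $|u|\le e^{\lambda t}P_t|u|$ and $|\nabla u|\le e^{\lambda t}P_t|\nabla u|$, so it and its gradient are bounded. Both proofs therefore apply unchanged.

A compact $n$-dimensional Alexandrov space of nonnegative curvature, with its Hausdorff measure, is an $\mathrm{RCD}(0,n)$ space \cite{Pet,KMS}. So is the closure of a bounded convex domain $\Omega\subset\R^n$, with Lebesgue measure. In the latter case the energy is the Dirichlet integral on $H^1(\Omega)$, whose eigenvalues are the Neumann eigenvalues.
\end{proof}

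\end{document}
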